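\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RR}{\mathcal{R}}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Real}{Real}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Universality of unimodular fans]{Universality and undecidability for unimodular fans and toric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper brings Diophantine equations into the classification of complete unimodular fans. We prove that, for each $n\geq 12$, no algorithm decides whether a simple $n$-polytope is the combinatorial type of such a fan. More precisely, from any integer polynomial we construct a simple $n$-polytope whose unimodular realizations are sent by an affine map onto the integer zeros of the polynomial. The proof combines shears in disjoint wedges, which multiply integers, with a system of bistellar flips, which forces prescribed linear relations among the rays. In the last part we translate these results to smooth complete toric varieties, not necessarily projective. In particular, there is a dimension and a Picard number for which these varieties do not form finitely many polynomial families, in contrast with the known classifications in small dimension or small Picard number.
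\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{What is new}

We encode Diophantine equations in the combinatorics of a fan, and use this to put limits on any possible classification of unimodular fans.

A complete fan in $\R^n$ is \emph{unimodular} if each maximal cone is generated by a basis of $\Z^n$. Its cones form a simplicial $(n-1)$-sphere, and a sphere that arises in this way is called \emph{fanlike}. Oda~\cite{Oda} classified these fans for $n=2$. For every $n\geq 3$, Pelayo and Santos~\cite[Section~2.3]{PS} found unimodular fans with arbitrarily many rays that refine no other one, and concluded that a classification like Oda's should not be expected. An infinite list of minimal objects could still have a good description, so this leaves open whether there is an actual obstruction. We show that in high dimension there is one.

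Two results stand out.
\begin{itemize}
\item For each $n\geq 12$ it is undecidable whether a simplicial $(n-1)$-sphere is fanlike, even if the sphere is known to be the boundary of a polytope.
\item Every recursively enumerable set of integers is an affine image of the set of unimodular fans on one fixed sphere.
\end{itemize}

Like Oda, we consider all complete unimodular fans. The fans we construct need not be normal fans of polytopes, and we make no claim about the subclass that comes from Delzant polytopes, that is, from symplectic toric manifolds.

\subsection{From fans to toric manifolds and back}

Complete unimodular fans correspond to \emph{toric manifolds}, by which we mean smooth complete complex toric varieties. A fan in $\R^n$ with $m$ rays gives a manifold of Picard number $m-n$.

Toric manifolds of Picard number two were classified by Kleinschmidt~\cite{Kl} and those of Picard number three by Batyrev~\cite{Ba}. Choi and Park~\cite{CP1,CP2} showed that the fanlike spheres of any given Picard number are iterated wedges of finitely many \emph{seeds}. On this basis Choi, Jang and Vall\'ee~\cite{CJV} settled Picard number four, where there are $59$ fanlike seeds. See~\cite{CV} for work on Picard number five. In these classifications the fans on a given sphere are listed by finitely many matrices with integer parameters.

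The first step of such a classification is to know which spheres are fanlike. Answering a question of Ewald, Gretenkort, Kleinschmidt and Sturmfels~\cite{GKS} showed that the boundary of a polytope need not be. Suyama~\cite{Su} showed that all $2$-spheres with at most $18$ vertices are. The lack of a general characterization is singled out in~\cite{CJV} as a significant barrier to classification.

Our main theorem is an integer counterpart of the universality theorems of Mn\"ev~\cite{Mn} and Richter-Gebert~\cite{RG} for realization spaces of polytopes. Over the reals, realizability remains decidable by Tarski's theorem. Over the rationals, Sturmfels~\cite{St} related it to Hilbert's tenth problem for $\mathbb{Q}$. These theorems rest on incidence conditions. A unimodular fan offers none: its sphere only prescribes that certain determinants be $\pm1$ and that the cones fit together.

\subsection{Main results}

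\subsubsection{Forcing linear relations}
Theorem~\ref{thm:force} and Proposition~\ref{prop:linear} show that linear relations among the rays can be replaced by pure combinatorics, at the cost of eight dimensions. We join the given sphere with two auxiliary ones and perform bistellar flips, which act as cobordisms in the sense of Morelli~\cite{Mo}. The difficulty is that a flip deletes facets, whose determinants are then no longer prescribed. Proposition~\ref{prop:guard} is the rigidity statement that recovers them.

\subsubsection{Universality}
Theorem~\ref{thm:universal} associates to each integer polynomial a polytopal sphere whose realizations are sent by an affine map onto the integer zeros of the polynomial. Multiplication comes from composing two piecewise linear shears of $\R^4$, one of which moves the axis of the other.

\subsubsection{Consequences for toric manifolds}
The existence of a toric manifold over a simple $n$-polytope is undecidable for $n\geq 12$ (Theorem~\ref{thm:undecidable}). There is a simple $12$-polytope whose toric manifolds do not form finitely many polynomial families (Corollary~\ref{cor:families}). The number of fanlike seeds is not a computable function of the Picard number (Corollary~\ref{cor:seeds}).

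\subsection{Structure of the paper}

Section~\ref{sec:basic} reviews unimodular fans and proves the rigidity statement. Section~\ref{sec:force} shows how to force linear relations, and Section~\ref{sec:dioph} proves the universality theorem. No algebraic geometry is needed up to that point. Section~\ref{sec:toric} contains the translation to toric manifolds.

\section{Unimodular fans: basic theory and a rigidity statement}\label{sec:basic}

Our general reference for fans is~\cite{CLS}.

\subsection{Realizations of a simplicial sphere}

A simplicial sphere $K$, with vertex set $V(K)$, has \emph{rank} $n$ if its facets have $n$ vertices. It is \emph{polytopal} if it is dual to a simple $n$-polytope. A \emph{wall} is a face with $n-1$ vertices. The two facets containing a wall are \emph{adjacent}, and the two vertices that complete it are \emph{opposite}.

We write $*$ for the join and $\partial X$ for the complex of proper subsets of a set $X$. We abbreviate $X\setminus\{v\}$ to $X-v$ and $X\cup\{v\}$ to $X+v$. For a function $\phi$ on the vertices we put
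\[
\phi(X):=\sum_{v\in X}\phi(v).
\]

\begin{definition}
A \emph{realization} of a sphere $K$ of rank $n$ is a map $\lambda\colon V(K)\to\Z^n$ that sends each facet to a basis of $\Z^n$, and for which the relative interiors of the cones spanned by the faces of $K$ partition $\R^n$. The sphere is \emph{fanlike} if it has a realization.
\end{definition}

Fix an ordered facet $\sigma$. Each realization is $\GL(n,\Z)$-equivalent to exactly one that sends $\sigma$ to the standard basis. These normalized realizations form a set of integer matrices
\[
\Real(K,\sigma)\subset\Z^{n\times|V(K)|}.
\]
When a realization is fixed we identify vertices with vectors, and write $\lin X$ for the linear span of $X$.

\begin{lemma}\label{lem:basic}
Let $\lambda$ be a realization of $K$.
\begin{enumerate}
\item For each face $Y$, projection to $\Z^n/(\Z^n\cap\lin Y)$ induces a realization of the link of $Y$.
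\item If the link of $Y$ is $\partial X$, then $\lambda(X)$ is an integer combination of the vertices of $Y$. In particular, the sum of two opposite vertices lies in the span of their wall.
\item No line through the origin contains three vertices.
\item If a minimal non-face $X$ is linearly dependent, then $\lin X$ contains no vertex outside $X$.
\item Let $\lambda'$ be another realization. The linear maps that take $\lambda$ to $\lambda'$ on the various facets lie in $\GL(n,\Z)$ and all have the same determinant.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the star construction of~\cite[Section~3.2]{CLS}. In (2), the images of the vertices of $X$ have a positive dependence, and omitting any one of them leaves a lattice basis. So their sum is zero. Part (3) holds because distinct vertices span distinct rays.

In (4), the dependence on $X$ has no zero coefficient. If both signs occurred, the cones of two disjoint faces would have a common relative interior point. So the dependence is positive, and the cones of $\partial X$ cover $\lin X$.

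Part (5) holds for two adjacent facets, because opposite vertices lie on opposite sides of their wall. It follows for all facets by connectivity.
\end{proof}

\subsection{Blow-ups, flips and shears}

The \emph{blow-up} of a facet $\sigma$ replaces it by $x*\partial\sigma$, where $x$ is a new vertex with $\lambda(x)=\lambda(\sigma)$. This produces a realization and preserves polytopality of the sphere. We use two further operations.

\begin{lemma}\label{lem:moves}
Let $\lambda$ be a realization of $K$.
\begin{enumerate}
\item Suppose that a face $Y$ has link $\partial X$, where $|X|,|Y|\geq2$ and $\lambda(X)=\lambda(Y)$. Then $\lambda$ also realizes the sphere obtained by the \emph{flip} that replaces $\partial X*Y$ with $X*\partial Y$.
\item If a homeomorphism $T$ of $\R^n$ is linear on each cone and $T(\Z^n)=\Z^n$, then $T\circ\lambda$ is a realization of $K$.
\end{enumerate}
\end{lemma}

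\begin{proof}
In (1), $X\cup Y$ is a circuit with coefficients $\pm1$. The two complexes are the two triangulations of the cone that it spans. Both are unimodular, and both have boundary $\partial X*\partial Y$. In (2), $T$ maps the lattice points of each cone bijectively onto those of its image.
\end{proof}

Given finitely many rational hyperplanes in $\R^n$, one can compute a unimodular fan with polytopal sphere such that each cone lies in a closed half-space of each hyperplane. Indeed, after adding the coordinate hyperplanes, the arrangement is the normal fan of a zonotope, and stellar subdivisions make it unimodular~\cite[Theorem~11.1.9]{CLS}.

The next example shows the kind of shear used in Section~\ref{sec:dioph}, and why it can destroy polytopality of the fan. Threefolds of this Picard number were classified by Oda; see~\cite{Oda,FS}.

\begin{example}
Take the fan of the eight octants of $\R^3$. Subdivide the wedge $\{v_1,v_2\geq0\}$ by joining $(1,1,x)$ to $e_1,e_2,\pm e_3$. Subdivide the wedge $\{v_1,v_3\leq0\}$ by joining $(-1,y,-1)$ to $-e_1,-e_3,\pm e_2$. The result is a unimodular fan for all $x,y\in\Z$. Suppose it is the normal fan of a polytope with widths $\ell_2,\ell_3$ along the last two coordinates. Convexity across the walls gives $\ell_2>|x|\ell_3$ and $\ell_3>|y|\ell_2$, so $xy=0$.
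\end{example}

\subsection{A sphere that remembers a deleted facet}

Let $G$ be the sphere of rank five with vertices $i^+,i^-$ for $i\in\{0,\dots,5\}$ and facets
\[
I^+\cup J^-,\qquad |I|=2,\quad |J|=3,\quad I\cap J=\emptyset.
\]
It is dual to the simple polytope $\{p\in[0,1]^6\mid\sum p_i=5/2\}$. The normal fan of this polytope is the realization $i^\pm\mapsto\pm e_i$ in $\Z^6/\Z(1,\dots,1)$. This sphere is a Bier sphere~\cite{BPSZ}, and its fan is a close relative of the del Pezzo fans of Voskresenskij and Klyachko~\cite{VK}.

Fix $A=\{1,2\}$, $B=\{3,4,5\}$ and the facet $\gamma=A^+\cup B^-$. Suspend $G$ with two new vertices $t_1,t_2$ and flip the wall $\gamma$. The resulting sphere $\widehat G$ has facets
\[
\tau+t_1,\quad \tau+t_2\quad(\tau\neq\gamma\text{ a facet of }G),
\qquad\quad \gamma-v+t_1+t_2\quad(v\in\gamma).
\]

\begin{proposition}\label{prop:guard}
Let $\gamma'$ be a facet of $G$ adjacent to $\gamma$. In every realization of $\widehat G$ we have $\gamma\subset\lin\gamma'$.
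\end{proposition}

\begin{proof}
Put $z=t_1+t_2$, which is not zero. Each facet $\tau\neq\gamma$ of $G$ is a wall of $\widehat G$ with opposite vertices $t_1,t_2$. So the hyperplane $\lin\tau\subset\R^6$ contains $z$. For $v\in\gamma$, let $\gamma_v$ be the facet of $G$ adjacent to $\gamma$ that misses $v$. The vectors of $\gamma-v$ together with $z$ are independent, so
\begin{equation}\label{eq:hyp}
\lin\gamma_v=\lin\big((\gamma-v)\cup\{z\}\big).
\end{equation}
If the vectors of $\gamma$ together with $z$ are dependent, this hyperplane contains $v$ and we are done. Assume instead that they form a basis of $\R^6$. Then the five hyperplanes~\eqref{eq:hyp} are distinct. We derive a contradiction.

Call the faces $I^+$ with $|I|=2$ and $J^-$ with $|J|=3$ \emph{nodes}. Each facet of $G$ is the union of two nodes. The facets containing a node $X$ use six vertices in all, and each of them omits one of those outside $X$. A node $X\not\subset\gamma$ is \emph{bent} if these six vectors are independent, and \emph{marked} if $z\in\lin X$. If $X$ is not bent, all facets containing it span the same hyperplane. If $X$ is bent, they span different hyperplanes with intersection $\lin X$, so $X$ is marked. We make three observations.

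(a) No facet contains two marked nodes, since its vertices are independent.

(b) If two marked nodes $X,X'$ differ by exchanging one vertex, then $z\in\lin(X\cap X')$. This is clear when $X\cup X'$ is independent. Otherwise pass to the link of $t_2$, where $z$ becomes the vertex $t_1$. There $X\cup X'$ is a dependent minimal non-face whose span contains $t_1$, against Lemma~\ref{lem:basic}(4). Since $z\notin\lin\gamma$, it follows that for each $a\in A$ at most one node $(A-a+i)^+$ is marked. Likewise, for each $b\in B$ at most one node $(B-b+i)^-$ is marked.

(c) The vertex $0^+$ lies in $\gamma_v$ for all $v\in A^+$, so $0^+\in\lin(B^-\cup\{z\})$ by~\eqref{eq:hyp}. Hence, if $z\in\lin(A+0)^+$, then $0^+$ is a multiple of $z$. In the same way, if $z\in\lin(B+0)^-$, then $0^-$ is a multiple of $z$. These cannot both happen, because $0^+$, $0^-$ and $t_1$ would then lie on one line in the link of $t_2$.

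For $a\in A$ and $b\in B$ there is a sequence of five facets from $\gamma_{a^+}$ to $\gamma_{b^-}$, all different from $\gamma$, in which consecutive facets share the nodes
\begin{equation}\label{eq:four}
(A-a+0)^+,\quad (B-b+a)^-,\quad (A-a+b)^+,\quad (B-b+0)^-.
\end{equation}
The first and last facets span different hyperplanes, so one of these four nodes is bent. By (b), the second node is marked for at most three pairs $(a,b)$, and the third for at most two. There are six pairs. So for some pair the first or the fourth node is bent.

The rest of the proof uses only that $|A|,|B|\geq2$, so by symmetry we assume it is the first. By (c), $0^+$ is a multiple of $z$. Then for all $a$ and $b$ the first node of~\eqref{eq:four} is marked. The other three are not, by (a), (b) and (c) respectively. Thus $(A-a+0)^+$ is bent for every $a\in A$.

Fix distinct $b,b'\in B$ and put $B'=B-b-b'$. For $a\in A$, consecutive nodes in the cyclic sequence
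\[
(A-a+0)^+,\ (B-b+a)^-,\ (A-a+b)^+,\ (B'+a+0)^-,\ (A-a+b')^+,\ (B-b'+a)^-
\]
form facets different from $\gamma$. As we go around, the hyperplane changes at the first node. It does not change at the second, third, fifth or sixth, which are not marked. So it changes at the fourth. Hence $(B'+a+0)^-$ is marked for every $a\in A$. By (b) we get $z\in\lin(B'+0)^-$, which contradicts (c).
\end{proof}

\section{Forcing linear relations among the rays}\label{sec:force}

\begin{definition}
A \emph{barycentric relation} on a sphere $K$ is an equation $\sum_\sigma c_\sigma\lambda(\sigma)=0$, where $\sigma$ runs over the facets of $K$ and the $c_\sigma$ are integers with sum zero.
\end{definition}

\begin{theorem}\label{thm:force}
Let $K$ be a polytopal sphere of rank $d$ and let $\RR$ be a finite set of barycentric relations on $K$. One can compute a polytopal sphere $K'$ of rank $d+8$, and a face $\theta$ of $K'$ with link $K$, with the following property. A realization of $K$ is induced by a realization of $K'$ if and only if it satisfies $\RR$.
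\end{theorem}

The proof occupies Sections~\ref{sec:drum} to~\ref{sec:polytopal}.

\subsection{The drum and the sphere $K'$}\label{sec:drum}

We may assume that $\RR$ has $r\geq1$ elements. Write the $i$-th one as
\begin{equation}\label{eq:rel}
\sum_{k=1}^N\epsilon_{i,k}\,\lambda(\sigma_{i,k})=0,
\qquad \epsilon_{i,k}=\pm1,\qquad \sum_{k=1}^N\epsilon_{i,k}=0.
\end{equation}
By appending cancelling pairs $\lambda(\sigma)-\lambda(\sigma)$ we may assume that all relations have the same length $N$, that each contains such a pair, and that $N$ is at least twice the number of facets of $K$.

Take an $N$-gon $\{u\in\R^2\mid\langle p_k,u\rangle\leq\beta_k\}$ with unimodular normal fan, with primitive normals $p_k$ indexed cyclically by $k\in\Z/N$. Dilate it until subtracting any constant in $[0,r^2]$ from all the $\beta_k$ leaves the normal fan unchanged. Define
\[
Q=\big\{(u,h)\in\R^2\times[-1,2r]\ \big|\ \langle p_k,u\rangle+ih\leq\beta_k+i^2\ \text{ for all $k$ and $0\leq i\leq r$}\big\}.
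\]
For $h\in[-1,2r]$, the minimum of $i^2-ih$ over $i$ lies in $[-r^2,0]$. It is attained twice exactly when $h\in\{1,3,\dots,2r-1\}$. Hence the normal fan of $Q$ has generators $\pm e_3$ and $w_{i,k}=(p_k,i)$. Its maximal cones are the \emph{quadrilaterals}
\[
\{w_{i-1,k},\,w_{i-1,k+1},\,w_{i,k},\,w_{i,k+1}\},\qquad 1\leq i\leq r,
\]
and the $2N$ \emph{caps} $\{-e_3,w_{0,k},w_{0,k+1}\}$ and $\{e_3,w_{r,k},w_{r,k+1}\}$.

We subdivide this fan. Each cone that gets subdivided is called a \emph{cell}. A cell $c$ comes with two sets of vertices $s_c,t_c$ and a facet $\sigma_c$ of $K$.
\begin{itemize}
\item Each quadrilateral is a cell $c=(i,k)$, with $\sigma_c=\sigma_{i,k}$. If $\epsilon_{i,k}=1$ we put $t_c=\{w_{i,k+1},w_{i-1,k}\}$ and $s_c=\{w_{i,k},w_{i-1,k+1}\}$. If $\epsilon_{i,k}=-1$ we exchange the two sets. We triangulate the cell with the diagonal $s_c$.
\item For each facet $\sigma$ of $K$ we choose three caps, using no cap twice, and blow them up. Each is a cell $c$ with $\sigma_c=\sigma$. The set $t_c$ is the old cap, and $s_c$ consists of the new vertex.
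\end{itemize}
The result is a unimodular fan in $\R^3$. We call its sphere $D$ the \emph{drum}. The triangles of $D$ in a cell $c$ are those of $\partial t_c*s_c$, and the generators in $t_c$ have the same sum as those in $s_c$. At least one cap is not a cell. Fix one and call it $\tau_0$.

\begin{lemma}\label{lem:drum}
Let $(\delta_c)$ be elements of an abelian group, indexed by the cells. There is a function $\phi$ on $V(D)$ with $\phi(t_c)-\phi(s_c)=\delta_c$ for all $c$ if and only if $\sum_k\epsilon_{i,k}\delta_{i,k}=0$ for all $i$.
\end{lemma}

\begin{proof}
Put $\psi_{i,k}=\phi(w_{i,k})-\phi(w_{i-1,k})$; these differences can be chosen freely. The equation of the quadrilateral $(i,k)$ reads $\psi_{i,k+1}-\psi_{i,k}=\epsilon_{i,k}\delta_{i,k}$. For fixed $i$, this cyclic system is solvable exactly under the stated condition. The equation of a cap is then solved by choosing $\phi$ at its new vertex.
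\end{proof}

Put $\kappa_c=\sigma_c\cup\gamma$, a facet of $K*G$. In the join $K*G*D$, the face $s_c\cup\kappa_c$ has link $\partial t_c$. We define $K'$ by performing, for every cell $c$, the flip
\begin{equation}\label{eq:flip}
\partial t_c*(s_c\cup\kappa_c)\ \longrightarrow\ t_c*\partial(s_c\cup\kappa_c).
\end{equation}
Different flips remove different facets. The set $t_c$ is not a face of $D$, and it lies in no other cell. So the flips do not interfere with one another, and the link of $t_c$ in $K'$ is $\partial(s_c\cup\kappa_c)$.

No facet containing $\tau_0$ is removed or created. Hence the face $\theta=\gamma\cup\tau_0$ has link $K$. The rank of $K'$ is $d+5+3$.

\subsection{Realizations that satisfy the relations extend}

Let $\lambda$ be a realization of $K$ that satisfies $\RR$. Its product with the realization of $G$ given above is a realization of $K*G$ in $\Z^{d+5}$, which we still call $\lambda$. By both equalities in~\eqref{eq:rel}, the vectors $\delta_c=\lambda(\kappa_c)$ satisfy the condition of Lemma~\ref{lem:drum}. Let $\phi\colon V(D)\to\Z^{d+5}$ be a corresponding function, extended linearly on each cone of the drum.

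Apply the shear $(v,w)\mapsto(v+\phi(w),w)$ to the product fan. By Lemma~\ref{lem:moves}(2) we obtain the realization
\[
v\mapsto(\lambda(v),0)\quad(v\in V(K*G)),\qquad w\mapsto(\phi(w),w)\quad(w\in V(D))
\]
of $K*G*D$. In it, $t_c$ and $s_c\cup\kappa_c$ have the same sum for every cell $c$. By Lemma~\ref{lem:moves}(1) it also realizes $K'$. On the link of $\theta$ it induces the given realization of $K$.

\subsection{Every realization of $K'$ satisfies the relations}

Let $\lambda$ be any realization of $K'$. Fix a facet $\gamma'$ of $G$ adjacent to $\gamma$, and let $u$ be the vertex of $\gamma\setminus\gamma'$. For a facet $\sigma$ of $K$ put $\kappa=\sigma\cup\gamma$ and $\kappa'=\sigma\cup\gamma'$. No facet containing $\gamma'$ is removed or created in~\eqref{eq:flip}, so the link of $\kappa'$ is $D$. A bar denotes the image modulo $\lin\kappa'$.

\begin{lemma}\label{lem:flat}
For every facet $\sigma$ of $K$ we have $\lin\kappa=\lin\kappa'$.
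\end{lemma}

\begin{proof}
Let $c$ be one of the three caps with $\sigma_c=\sigma$. Write $s_c=\{x\}$ and $t_c=\{t_1,t_2,t_3\}$. Only the flip of $c$ involves the vertex $x$. So the link of $\sigma+x+t_3$ in $K'$ has facets $\tau+t_1$ and $\tau+t_2$ for the facets $\tau\neq\gamma$ of $G$, and $\gamma-v+t_1+t_2$ for $v\in\gamma$. This link is $\widehat G$. Proposition~\ref{prop:guard} gives $u\in\lin(\kappa'+x+t_3)$, that is, $\bar u\in\lin\{\bar x,\bar t_3\}$.

By symmetry, $\bar u\in\lin\{\bar x,\bar t_2\}$ as well. Since $\{x,t_2,t_3\}$ is a triangle of $D$, the vector $\bar u$ is a multiple of $\bar x$. This holds for three different vertices $x$ of $D$, so $\bar u=0$ by Lemma~\ref{lem:basic}(3). Thus $\lin\kappa\subset\lin\kappa'$. Both sets are faces of the same size, so the spans are equal.
\end{proof}

\begin{lemma}\label{lem:pin}
For every quadrilateral cell $c$ we have $\lambda(t_c)-\lambda(s_c)=\lambda(\kappa_c)$.
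\end{lemma}

\begin{proof}
Write $s_c=\{s_1,s_2\}$ and $t_c=\{t_1,t_2\}$, and take $\sigma=\sigma_c$. By Lemma~\ref{lem:basic}(2), applied to the face $t_c$, there are integers $a_1,a_2$ with
\[
s_1+s_2+\lambda(\kappa)=a_1t_1+a_2t_2.
\]
We must show that $a_1=a_2=1$. By Lemma~\ref{lem:flat} we have $\bar s_1+\bar s_2=a_1\bar t_1+a_2\bar t_2$. The edge $s_c$ is a wall of $D$, so $\bar t_1+\bar t_2=m_1\bar s_1+m_2\bar s_2$ for some integers $m_1,m_2$. Comparing coefficients in the basis $\bar s_1,\bar s_2,\bar t_1$ gives $a_1=a_2$ and $a_2m_1=1$. Hence $a_1=a_2=\pm1$.

Suppose that $a_1=a_2=-1$. Then $\bar s_1+\bar s_2+\bar t_1+\bar t_2=0$, so the four cones spanned by three of these vectors cover $\R^3$. By Lemma~\ref{lem:flat}, the links of $\kappa$ and $\kappa'$ are realized in the same space by the same vectors. Two of the four cones are maximal cones in the link of $\kappa'$, and the other two are maximal cones in the link of $\kappa$. The cap $\tau_0$ is a different facet of both links, so the interior of its cone meets none of the four. This is a contradiction.
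\end{proof}

Now apply the ``only if'' part of Lemma~\ref{lem:drum} to the restriction of $\lambda$ to $V(D)$. Together with Lemma~\ref{lem:pin}, it gives
\[
\sum_k\epsilon_{i,k}\big(\lambda(\sigma_{i,k})+\lambda(\gamma)\big)=0\qquad(1\leq i\leq r).
\]
The terms $\lambda(\gamma)$ cancel. So the relations $\RR$ hold in $\Z^{d+8}$, and therefore also in the realization induced on the link of $\theta$.

\subsection{The sphere $K'$ is polytopal}\label{sec:polytopal}

Let $P$ be a simple polytope dual to $K*G$. For a facet $\kappa$ of $K*G$, let $\Omega_\kappa$ be the set of affine functions that are negative at the vertex of $P$ dual to $\kappa$ and positive at all its other vertices. This is a nonempty open cone, so every affine function is a difference of two of its elements.

Each relation~\eqref{eq:rel} contains a cancelling pair. We can therefore choose $\ell_c\in\Omega_{\kappa_c}$ for all cells so that $\sum_k\epsilon_{i,k}\ell_{i,k}=0$ for all $i$. Lemma~\ref{lem:drum} gives affine functions $\phi_w$, for $w\in V(D)$, with $\phi(t_c)-\phi(s_c)=\ell_c$. Put $\beta_w=\max_{q\in Q}\langle w,q\rangle$. For small $\varepsilon>0$ consider the polytope
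\[
P'=\big\{(p,q)\in P\times\R^3\ \big|\ \langle w,q\rangle\leq\beta_w+\varepsilon\phi_w(p)\ \text{ for all }w\in V(D)\big\}.
\]
We determine which sets of inequalities are tight at points of $P'$. Such a set has the form $Y\cup X$. Here $Y$ is the face of $K*G$ dual to the face of $P$ that has $p$ in its relative interior, and $X\subset V(D)$.

Since $\varepsilon$ is small, $X$ is contained in the set of inequalities that are tight at some vertex of $Q$. That set is either a cap that is not a cell, or $s_c\cup t_c$ for a cell $c$. In the first case all subsets $X$ occur with all faces $Y$.

In the second case, the slacks of the four inequalities can be any small nonnegative numbers subject to one condition: the sum over $t_c$ minus the sum over $s_c$ equals $\varepsilon\ell_c(p)$. This gives the following possibilities for $X\subset s_c\cup t_c$.
\begin{center}
\begin{tabular}{l|l|l}
$X$ contains & condition on $p$ & possible faces $Y$\\ \hline
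neither $s_c$ nor $t_c$ & none & all\\
$s_c$ but not $t_c$ & $\ell_c(p)>0$ & $Y\neq\kappa_c$\\
$t_c$ but not $s_c$ & $\ell_c(p)<0$ & $Y\subseteq\kappa_c$\\
both & $\ell_c(p)=0$ & $Y\subsetneq\kappa_c$
\end{tabular}
\end{center}
By~\eqref{eq:flip}, the sets $Y\cup X$ so obtained are exactly the faces of $K'$. Hence $P'$ is simple and dual to $K'$. This completes the proof of Theorem~\ref{thm:force}.\qed

\subsection{From barycentric relations to arbitrary linear relations}

The parity argument in the next proof comes from Joswig's theory of projectivities~\cite{Jo}.

\begin{proposition}\label{prop:linear}
Let $\Sigma$ be a complete unimodular fan in $\R^d$, with $d\geq4$. Let $E$ be a space of functions that are linear on the cones of $\Sigma$, given by a rational basis. One can compute a fan obtained from $\Sigma$ by blow-ups of facets, with sphere $K$, and a finite set $\RR$ of barycentric relations on $K$, with the following property. A realization of $K$ satisfies $\RR$ if and only if each of its coordinates is the restriction to $V(K)$ of a function in $E$.
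\end{proposition}

\begin{proof}
Fix a face $Y$ with $d-2$ vertices. Its link is a cycle. Blow up one or two of the facets containing $Y$, so that this cycle gets odd length. Blow up also two facets of $\Sigma$ that do not contain $Y$. This gives $K$. For each new vertex $x$, inserted in a facet $\sigma_x$, every $\mu\in E$ satisfies $\mu(x)=\mu(\sigma_x)$.

Let $\RR$ be a basis of the barycentric relations satisfied by all $\mu\in E$. The ``if'' part is then clear. Conversely, let $\lambda$ be a realization satisfying $\RR$. By linear duality, $\lambda=\lambda_E+\zeta$, where the coordinates of $\lambda_E$ lie in $E$ and the sum $\zeta(\sigma)$ is the same for all facets $\sigma$ of $K$. In particular, $\zeta$ takes equal values at opposite vertices.

We claim that $\zeta$ is constant. Vertices at distance two in the link of $Y$ are opposite. That link is an odd cycle, so $\zeta$ is constant on it. It contains a new vertex $x$ and a vertex of $\sigma_x$. Moreover, any two vertices of $\sigma_x$ are opposite across a wall containing $x$. So $\zeta$ is constant on $\sigma_x+x$, hence on a facet. Passing through walls, it is constant on $V(K)$. Call its value $w$.

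For every new vertex $x$ we now have $\lambda(\sigma_x)-\lambda(x)=(d-1)w$. By Lemma~\ref{lem:basic}(2), the left side is a multiple of $\lambda(x)$. There are at least three new vertices, so $w=0$ by Lemma~\ref{lem:basic}(3).
\end{proof}

\section{Diophantine equations and universality}\label{sec:dioph}

\subsection{Shears in disjoint wedges}

For $j=1,\dots,J$ put $b_j=(1,j,j^2)$ and $b_j'=(0,1,2j)$. The half-planes $\R b_j+\R_{\geq0}b_j'$ meet one another only at the origin. Indeed, a nonzero point $v=\alpha b_j+sb_j'$ with $s\geq0$ satisfies $\alpha=v_1$ and $s^2=v_2^2-v_1v_3$. So $v$ determines $\alpha$ and $s$, and then it determines $j$. Such families of disjoint great semicircles also appear in Panina's work on hyperbolic polytopes~\cite{Pa}.

Thicken the half-planes slightly to wedges
\[
U_j=\{\ell_j\geq0,\ \ell_j'\geq0\},
\]
where $\ell_j,\ell_j'$ are independent integer functionals vanishing on $b_j$. In the space left over, choose simplicial cones
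\[
C_j=\{m_j\geq0,\ m_j'\geq0,\ m_j''\geq0\},\qquad 0\leq j\leq J,
\]
each defined by three independent integer functionals. We require that any two of the cones $U_j$ and $C_j$ meet only at the origin. Such data can be found by a search.

Take a complete unimodular fan in $\R^3$ in which all the $U_j$ and $C_j$ are unions of cones. Let $\tilde g_j$ be the function, linear on its cones, that equals $v_1$ at the generators $v\in U_j$ and vanishes at all other generators. Then $\tilde g_j(v)=v_1$ on $U_j$, and $\tilde g_j=0$ on the other wedges and on all the $C_i$.

Pass to $\R^4=\R^3\times\R$ and write $e=e_4$. We regard the functions above as functions on $\R^4$ that do not depend on $v_4$. For $1\leq j\leq J$ define
\[
f_j=\max\{0,\min\{\ell_j,\ell_j',v_4\}\},\qquad
h_j=\max\{0,\min\{m_j,m_j',m_j''\}\},\qquad
g_j=\tilde g_j+h_j.
\]
All of these take integer values on $\Z^4$. The function $f_j$ is supported in $U_j\times\R$ and is invariant under translation along $b_j$. The function $g_j$ is invariant under translation along $e$.

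\begin{lemma}\label{lem:shear}
Let $\Sigma$ be a complete unimodular fan in $\R^4$ on whose cones all $f_j,g_j,h_j$ are linear. Let $L$ be a linear endomorphism of $\R^4$, let $\xi_j,\eta_j\in\R^4$, and put
\[
T(v)=Lv+\sum_jg_j(v)\,\xi_j+\sum_jf_j(v)\,\eta_j.
\]
The restriction of $T$ to the generators of $\Sigma$ realizes the sphere of $\Sigma$ if and only if $L\in\GL(4,\Z)$ and there are integers $x_j,y_j$ with
\[
\xi_j=x_j\,Le,\qquad \eta_j=y_j\,L(b_j+x_je).
\]
\end{lemma}

\begin{proof}
For the ``if'' part we may take $L=\id$. The maps
\[
T_x(v)=v+\sum_jx_jg_j(v)\,e,\qquad T_y(v)=v+\sum_jy_jf_j(v)\,b_j
\]
are homeomorphisms preserving $\Z^4$, with inverses $T_{-x}$ and $T_{-y}$. The map $T_y$ preserves each $U_j\times\R$, where $g_j=v_1$ and the other $g_i$ vanish. Since $b_j$ has first coordinate $1$, we get $g_j\circ T_y=g_j+y_jf_j$. Hence $T=T_x\circ T_y$, and Lemma~\ref{lem:moves}(2) applies.

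Conversely, suppose that $T$ gives a realization. By Lemma~\ref{lem:basic}(5), all linear pieces of $T$ lie in $\GL(4,\Z)$ and have the same determinant. On $C_0\times\R$ we have $T=L$. After composing with $L^{-1}$ we may assume that $L=\id$, so all pieces have determinant $1$.

On $C_j\times\R$ the pieces are $v\mapsto v+m(v)\xi_j$, for $m\in\{m_j,m_j',m_j''\}$. Their determinants are $1+m(\xi_j)$. So $\xi_j=x_je$ for some real number $x_j$.

On $U_j\times\R$ the pieces are $L_j\colon v\mapsto v+x_jv_1e$, and $v\mapsto L_jv+\ell(v)\eta_j$ for $\ell\in\{\ell_j,\ell_j',v_4\}$. Integrality of the first gives $x_j\in\Z$. The others have determinants $1+\ell(L_j^{-1}\eta_j)$. The common kernel of the three functionals is $\R b_j$, so
\[
\eta_j=y_jL_jb_j=y_j(b_j+x_je)
\]
for some real number $y_j$. Integrality of the piece with $\ell=v_4$ gives $y_j\in\Z$.
\end{proof}

\subsection{Multiplication}

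Let $F\in\Z[X_1,\dots,X_k]$. By naming intermediate results, we turn the equation $F(x_1,\dots,x_k)=0$ into a system of affine equations and of equations $x_px_q=x_s$. For each product we add five new unknowns with consecutive indices, together with the affine equations
\begin{equation}\label{eq:block}
x_j=x_p,\qquad x_{j+1}=x_{j+2}=x_{j+3}=0,\qquad x_{j+4}=1.
\end{equation}
Let $J$ be the total number of unknowns.

We now write a homogeneous linear system $\mathcal S$ in unknowns $\xi_0,\xi_1,\dots,\xi_J,\eta_1,\dots,\eta_J$. Each affine equation $\alpha_0+\sum\alpha_jx_j=0$ contributes $\alpha_0\xi_0+\sum\alpha_j\xi_j=0$. Each product, with its block~\eqref{eq:block}, contributes
\begin{equation}\label{eq:mult}
\begin{aligned}
\eta_j-3\eta_{j+1}+3\eta_{j+2}-\eta_{j+3}&=\xi_s,\\
-\eta_{j+1}+3\eta_{j+2}-3\eta_{j+3}+\eta_{j+4}&=\xi_q.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:mult}
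Let $x\in\Z^J$. There is $y\in\Z^J$ for which the vectors
\[
\xi_0=e,\qquad \xi_j=x_je,\qquad \eta_j=y_j(b_j+x_je)
\]
solve $\mathcal S$ if and only if $x$ solves all the affine and product equations.
\end{lemma}

\begin{proof}
This is clear for the affine equations, so assume~\eqref{eq:block}. Up to scaling, the only dependence among four consecutive vectors $b_j$ has coefficients $(1,-3,3,-1)$. Hence the first three coordinates of~\eqref{eq:mult} say that $y_j=y_{j+1}=\dots=y_{j+4}$. The last coordinates say that $y_jx_p=x_s$ and $y_{j+4}=x_q$. These conditions can be met exactly when $x_px_q=x_s$. Different products involve different unknowns $y_j$.
\end{proof}

\subsection{The universality theorem}

\begin{theorem}\label{thm:universal}
Let $n\geq12$ and $F\in\Z[X_1,\dots,X_k]$. One can compute a polytopal sphere $K_F$ of rank $n$, an ordered facet $\sigma$ of it, and an affine map $\pi$ with rational coefficients, such that
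\[
\pi\big(\Real(K_F,\sigma)\big)=\{x\in\Z^k\mid F(x)=0\}.
\]
In particular, $K_F$ is fanlike if and only if $F$ has an integer zero.
\end{theorem}

\begin{proof}
Form the system $\mathcal S$ and the functions $f_j,g_j,h_j$. Compute a complete unimodular fan $\Sigma$ in $\R^4$, with polytopal sphere, on whose cones these functions are linear. Let $E$ be the space of functions
\[
\ell+\sum_j\xi_jg_j+\sum_j\eta_jf_j,
\]
where $\ell$ is linear and the real numbers $\xi_0:=\ell(e)$, $\xi_j$, $\eta_j$ solve $\mathcal S$. Proposition~\ref{prop:linear} gives a blow-up of $\Sigma$, with polytopal sphere $K$, and a set $\RR$ of barycentric relations.

The realizations of $K$ that satisfy $\RR$ are those of the form $T$ in Lemma~\ref{lem:shear} for which the vectors $\xi_0:=Le$, $\xi_j$, $\eta_j$ solve $\mathcal S$. By Lemmas~\ref{lem:shear} and~\ref{lem:mult}, they are the maps $L\circ T_x\circ T_y$ with $L\in\GL(4,\Z)$ and suitable $x,y\in\Z^J$. The vectors $(x_1,\dots,x_k)$ that occur are exactly the integer zeros of $F$.

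Choose an ordered facet $\sigma_0$ of $K$ whose cone meets the interior of $C_0\times\R$. All $f_j$ and $g_j$ vanish on it. So a realization $\lambda$ as above is normalized at $\sigma_0$ exactly when $L$ is the matrix $L_0$ that sends $\sigma_0$ to the standard basis. For $j\leq k$ choose a vertex $v^{(j)}$ of $K$ with $h_j(v^{(j)})\neq0$. It lies in $C_j\times\R$, so
\[
L_0^{-1}\lambda(v^{(j)})=v^{(j)}+x_j\,h_j(v^{(j)})\,e.
\]
Thus $x_j$ is a rational affine function of the entries of the normalized realization.

Apply Theorem~\ref{thm:force} to $K$ and $\RR$. We obtain a polytopal sphere $K'$ of rank $12$ and a face $\theta$. Order the facet $\sigma=\sigma_0\cup\theta$ with $\sigma_0$ first. In a matrix of $\Real(K',\sigma)$, the first four rows, restricted to the columns $V(K)$, form the induced realization of $K$ normalized at $\sigma_0$. By Theorem~\ref{thm:force}, the matrices so obtained are exactly the elements of $\Real(K,\sigma_0)$ that satisfy $\RR$. This proves the case $n=12$.

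For larger $n$, suspend $K'$ repeatedly. Suspension preserves polytopality. Every realization of a suspension induces one on the link of an apex, and every realization of that link arises in this way, from a product fan.
\end{proof}

\section{Translation to toric manifolds}\label{sec:toric}

\subsection{Toric manifolds over a simple polytope}

A toric variety is smooth and complete exactly when its fan is unimodular and complete~\cite[Theorem~3.1.19]{CLS}. A toric manifold lies \emph{over} a simple polytope $P$ if the sphere of its fan is dual to $P$. Equivalently, its invariant subvarieties form the face poset of $P$. All toric manifolds over $P$ have the same dimension and Picard number.

We use the following theorem of Davis, Putnam, Robinson and Matiyasevich.

\begin{theorem}[see \cite{Ma}]\label{thm:dprm}
Every recursively enumerable subset of $\Z^k$ is a coordinate projection of the set of integer zeros of an integer polynomial. No algorithm decides whether an integer polynomial has an integer zero.
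\end{theorem}

Together with Theorem~\ref{thm:universal}, it gives our main conclusion.

\begin{theorem}\label{thm:undecidable}
Let $n\geq12$.
\begin{enumerate}
\item No algorithm decides, from the face poset of a simple $n$-polytope $P$, whether there is a toric manifold over $P$.
\item For every recursively enumerable set $S\subset\Z^k$ there is a simple $n$-polytope $P$ such that $S$ is an affine image of the set of normalized ray matrices of toric manifolds over $P$.
\end{enumerate}
\end{theorem}

\subsection{Limits on a classification}

Whether a given integer matrix realizes a given sphere can be checked by linear programming. So the polytopes that carry a toric manifold can be enumerated. By Theorem~\ref{thm:undecidable}, those that do not carry one cannot. Hence no effective list of obstructions is complete.

\begin{corollary}
Let $n\geq12$.
\begin{enumerate}
\item There is no computable function $C$ such that every fanlike polytopal sphere of rank $n$ with $m$ vertices has a realization with entries at most $C(m)$ in absolute value.
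\item If ZFC is consistent, there is a simple $n$-polytope over which no toric manifold exists, but for which ZFC does not prove this.
\end{enumerate}
\end{corollary}

\begin{proof}
A function as in (1) would reduce the existence problem to a finite search. If (2) failed, we could decide the problem by searching at the same time for a realization and for a proof that there is none.
\end{proof}

A \emph{polynomial family} of realizations is a matrix of polynomials in finitely many parameters, each ranging over $\Z$ or $\Z_{\geq0}$, all of whose values are realizations of one sphere.

\begin{corollary}\label{cor:families}
There is a simple $12$-polytope such that the toric manifolds over it are not covered, up to isomorphism of fans, by finitely many polynomial families.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:undecidable}(2) to the set $S$ of powers of two, and suppose that finitely many families suffice. The sphere has finitely many automorphisms, so we may assume that the families cover all realizations up to $\GL(12,\Z)$. In each family the determinant of the normalizing facet is a polynomial with values $\pm1$, hence constant. So normalization turns each family into a polynomial family.

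It follows that $S$ is a finite union of images of polynomials. One of them is not constant, and it remains nonconstant in one variable after suitably fixing the others. But a nonconstant polynomial cannot take only powers of two as values, since it grows too slowly.
\end{proof}

Recall that a \emph{seed} is a sphere that is not a simplicial wedge of another sphere. A wedge preserves the Picard number, that is, the number of vertices minus the rank. By Choi and Park, a wedge of $K$ is fanlike if and only if $K$ is~\cite{CP1}, and the number $N(\rho)$ of fanlike seeds of Picard number $\rho$ is finite~\cite{CP2}. Its first values are $1,1,2,59$; see~\cite{CJV}.

\begin{corollary}\label{cor:seeds}
The function $N(\rho)$ is not computable.
\end{corollary}

\begin{proof}
Suppose it is. Given a polytopal sphere of Picard number $\rho$, undo wedges until a seed remains. Enumerate the complete unimodular fans of Picard number $\rho$, in all dimensions, until $N(\rho)$ non-isomorphic seeds have appeared among their spheres. Comparing our seed with this list decides whether the given sphere is fanlike. This contradicts Theorem~\ref{thm:undecidable}.
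\end{proof}

\subsection{Open questions}

The number $12=4+5+3$ comes from the three ingredients of the construction, and we do not expect it to be optimal.

\begin{question}
What is the smallest $n$ for which it is undecidable whether a simple $n$-polytope carries a toric manifold?
\end{question}

Our proofs use that the cones do not overlap. They therefore do not apply to the quasitoric manifolds of Davis and Januszkiewicz~\cite{DJ}, for which only the determinant conditions are imposed.

\begin{question}
Is it decidable whether a simple polytope carries a quasitoric manifold?
\end{question}

\end{document}
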